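\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{conjecture}[subsection]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{notation}[subsection]{Notation}

\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Red}{\mathrm{Red}}
\newcommand{\af}{\mathrm{af}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\col}{\mathrm{col}}

\begin{document}

\title[Regularity of Kazhdan-Lusztig cells]{Regularity of Kazhdan-Lusztig cells via cores}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any Coxeter system $(W,S)$ with $S$ finite, we find a finite set of elements, the cores, such that each $w\in W$ has a factor which is a core and lies in the two-sided cell of $w$. We deduce Casselman's conjecture: the reduced expressions of the elements of a left, right or two-sided Kazhdan-Lusztig cell form a regular language.
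\end{abstract}

\maketitle

\section{Introduction}

Kazhdan-Lusztig cells \cite{KL} organize the representations of Hecke algebras, but for most infinite Coxeter groups we have no description of them.

Brink and Howlett \cite{BH} showed that a finite automaton can decide whether a word is reduced. Casselman conjectured that a finite automaton can also decide whether a reduced word represents an element of a given cell (see \cite{Gu}). Gunnells \cite{Gu} proved this for affine Weyl groups. Belolipetsky, Gunnells and Scott \cite{BGS} treated planar hyperbolic groups, assuming a conjectural description of their cells. Cells have also been described for right-angled groups and groups with complete Coxeter graph \cite{Be,Xie}, and in rank three \cite{GX}. To our knowledge the general conjecture has remained open. In this paper we prove it for every Coxeter group of finite rank.

Short factors also appear in work of Libedinsky \cite{Li}. For an element $w$ of an extra-large Coxeter group, he looks at all the reduced expressions of $w$ at once and marks the dihedral pieces that appear in them, which he calls cores. Each core carries an idempotent, and these idempotents can be put in order by commutation relations. Their product cuts out a Soergel bimodule that contains the indecomposable $B_w$, in general strictly. So the short factors of $w$ do not quite give $B_w$, and one may ask whether they give its cell.

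They do, in any Coxeter group, once the notion of core is enlarged. Let $a$ be Lusztig's function. We call $m\in W$ a core if $a$ is strictly smaller on each proper factor of $m$. Every element has a factor which is a core and lies in the same two-sided cell. Our first result (Theorem \ref{cores}) is that \emph{there are only finitely many cores}. Lusztig had conjectured \cite[13.12(a)]{Lu} that $a(w)$ is attained on a factor of $w$ lying in a finite parabolic subgroup, and Shi \cite{Sh} found a counterexample. Our theorem says that the statement becomes true with factors of bounded length.

Here is the mechanism. If $x$ ends and $y$ begins with the longest element of the same finite parabolic subgroup, we correct the product $T_xT_y$ by an alternating sum of shorter products. In the resulting element $\Omega(x,y)$ only a bounded number of letters can cancel, apart from those coming from affine parabolic subgroups. We use these elements to show that certain products in the asymptotic ring are additive for the length, up to a constant. This bounds the length of the cores.

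An automaton reads only one reduced expression of $w$, and the letters of a core can be arbitrarily far apart in it. We gather them by commutation relations. To do so we colour the inversions of $w$ with finitely many colours, following an idea of Haglund and Wise \cite{HW}. This gives our second result (Theorem \ref{main}): \emph{every left, right or two-sided cell is regular}.

We borrow from \cite{Li} the word ``core''. The deep results that we need are the positivity theorem of Elias and Williamson \cite{EW} and the boundedness of $a$, due to Chen and Hu \cite{CH}.

Section 2 recalls the theory of cells and states the conjecture. Section 3 contains two results on roots. In Section 4 we introduce $\Omega(x,y)$, and in Section 5 we prove that the set of cores is finite. The automaton is built in Section 6.

\section{Casselman's conjecture}

\subsection{Cells}
Let $(W,S)$ be a Coxeter system with $S$ finite and length function $\ell$. We write $w=x.y$ when $w=xy$ and $\ell(w)=\ell(x)+\ell(y)$. In this case $x$ is a \emph{prefix} and $y$ is a \emph{suffix} of $w$. A \emph{factor} is a suffix of a prefix. Two elements $x,y$ have a greatest common prefix $x\wedge y$ \cite[\S 3.2]{BB}. The descent sets of $w$ are $D_L(w)$ and $D_R(w)$. For $I\subseteq S$, the subgroup generated by $I$ is $W_I$, and $w_I$ is its longest element when it is finite. The constants $\kappa,\kappa_1,\kappa_2,\ldots$ depend only on $(W,S)$.

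We use the conventions of \cite{Lu}. The Hecke algebra $\HH$ has a $\mathbb{Z}[v,v^{-1}]$-basis $\{T_w\}$, with $T_{x.y}=T_xT_y$ and $T_s^2=1+(v-v^{-1})T_s$. The coefficient of $T_1$ is a trace $\tau$, and $\tau(T_xT_y)=\delta_{xy,1}$. The Kazhdan-Lusztig basis satisfies
\begin{equation}\label{KL}
c_w\in T_w+\sum_{y<w}v^{-1}\mathbb{Z}[v^{-1}]\,T_y .
\end{equation}

\begin{definition}
Write $c_xc_y=\sum_z h_{x,y,z}c_z$. The preorders $\leq_L$ and $\leq_R$ are generated by the relations $z\leq_L y$ and $z\leq_R x$ for $h_{x,y,z}\neq0$. Together they generate $\leq_{LR}$. The classes of the associated equivalence relations $\sim_L$, $\sim_R$, $\sim_{LR}$ are the left, right and two-sided \emph{cells}.
\end{definition}

If $u$ is a suffix of $w$ then $w\leq_L u$, and if $u$ is a prefix of $w$ then $w\leq_R u$.

\begin{definition}
Put $a(z)=\sup_{x,y}\deg h_{x,y,z}$; it is finite by Theorem \ref{P} below. The \emph{asymptotic ring} $\mathbf{J}$ has a $\mathbb{Z}$-basis $\{t_w\}_{w\in W}$. The coefficient of $t_z$ in $t_xt_y$ is the coefficient of $v^{a(z)}$ in $h_{x,y,z}$.
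\end{definition}

By \cite{CH}, $W$ is bounded in the sense of \cite[13.2]{Lu}. Together with \cite{EW} and \cite[ch.~15]{Lu}, this gives Lusztig's properties P1--P15 \cite[14.2]{Lu}. The next theorem lists what we use. Its first four parts follow from these properties and \cite[8.6, 13.9]{Lu}, and the last one is \cite[9.11]{Lu}.

\begin{theorem}\label{P}
\begin{enumerate}
\item[(C1)] The function $a:W\to\mathbb{N}$ is bounded, and $a(w)=a(w^{-1})$.
\item[(C2)] Let $*$ be $L$, $R$ or $LR$. If $w\leq_* u$ then $a(w)\geq a(u)$, and equality implies $w\sim_* u$.
\item[(C3)] If $t_z$ occurs in $t_xt_y$, then $z\sim_L y$ and $D_R(x)=D_L(y)$.
\item[(C4)] The left cell of $w$ contains an involution $d_w$, depending only on this cell, such that $t_{d_w}$ occurs in $t_{w^{-1}}t_w$ and
$$t_wt_{d_w}=\pm t_w,\qquad t_{d_w}t_{w^{-1}}=\pm t_{w^{-1}}.$$
\item[(C5)] If $u,u'$ lie in the same left cell of $W_I$ and $D_L(y)\cap I=\emptyset$, then $uy\sim_L u'y$.
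\end{enumerate}
\end{theorem}

By (C4), $c_{d_w}$ occurs in $c_{w^{-1}}c_w$, so
\begin{equation}\label{half}
\ell(d_w)\leq 2\ell(w).
\end{equation}

\begin{definition}
An element $w$ is \emph{left minimal} (resp. \emph{right minimal}) if $a(u)<a(w)$ for every proper suffix (resp. prefix) $u$ of $w$. It is a \emph{core} if it is both.
\end{definition}

By (C2), a shortest suffix $u$ of $w$ with $a(u)=a(w)$ is left minimal and satisfies $u\sim_L w$. Likewise $w$ has a right minimal prefix in its right cell, and a factor in its two-sided cell which is a core.

\subsection{The conjecture}
For $X\subseteq W$, let $\Red(X)$ be the set of all reduced expressions of the elements of $X$. We say that $X$ is \emph{regular} if $\Red(X)$ is accepted by a finite automaton. The set $W$ is regular (\cite{BH}, \cite[\S 4.8]{BB}). Regular subsets of $W$ are stable under Boolean operations and under $X\mapsto X^{-1}$.

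\begin{conjecture}[Casselman]\label{conj}
Every left, right or two-sided cell of $W$ is regular.
\end{conjecture}

\section{Roots and affine subgroups}

\subsection{Reminders on roots}
Let $V=\bigoplus_{s\in S}\mathbb{R}\alpha_s$ be the geometric representation, with the form $(\alpha_s,\alpha_r)=-\cos(\pi/m(s,r))$. Let $\Phi=\Phi^+\sqcup\Phi^-$ be the root system. For $I\subseteq S$ let $V_I$ be the span of the $\alpha_s$ with $s\in I$, so that $\Phi_I=\Phi\cap V_I$ is the root system of $W_I$. The sum of the coordinates of a vector is denoted by $\hgt$.

The set of inversions of $w$ is $N(w)=\Phi^+\cap w\Phi^-$. An element $u$ is a prefix of $w$ if and only if $N(u)\subseteq N(w)$. We have $N(x.y)=N(x)\sqcup xN(y)$ and, for all $x,y$,
\begin{equation}\label{length}
\ell(xy)=\ell(x)+\ell(y)-2\,|N(x^{-1})\cap N(y)|.
\end{equation}

A root $\beta$ \emph{dominates} a root $\gamma$ if $w\beta\in\Phi^-$ implies $w\gamma\in\Phi^-$ for all $w\in W$. This is a $W$-invariant partial order on $\Phi$, reversed by the change of sign. A negative root never dominates a positive one. A positive root is \emph{small} if it dominates no other positive root. We need the following standard facts; see \cite{BH,Fu} and \cite[ch.~4]{BB} for the first three, and \cite{Br,HLR} for the last one.
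\begin{enumerate}
\item[(R1)] Two roots are comparable for dominance if and only if their product is at least $1$. In particular, if $\beta\in N(w)$ and $(\alpha_s,\beta)\geq1$, then $s\in D_L(w)$.
\item[(R2)] If $\beta,\gamma\in N(w)$, then $(\beta,\gamma)>-1$.
\item[(R3)] There are finitely many small roots. The product of two roots takes finitely many values in the interval $(-1,1)$.
\item[(R4)] A positive root has connected support, and its nonzero coordinates are at least $1$. Only finitely many positive roots have height below a given bound.
\end{enumerate}

We call $I\subseteq S$ \emph{affine} if $W_I$ is an irreducible affine Coxeter group, type $\tilde A_1$ included. Equivalently, $I$ is connected and there is a vector $\delta_I$ with positive coordinates on $I$, and zero elsewhere, which is orthogonal to $V_I$. In this case $\Phi_I$ is finite modulo $\mathbb{R}\delta_I$. We have $(\alpha_r,\delta_I)\leq0$ for all $r\in S$, with strict inequality exactly when $r\notin I$ and $r$ is adjacent to $I$ in the Coxeter graph. Let $\Phi_{\af}$ be the union of the $\Phi_I$ with $I$ affine.

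\subsection{A finiteness property of roots}
The next proof uses limits of normalized roots, as in \cite{HLR}.

\begin{proposition}\label{roots}
For each $b>0$, only finitely many $\beta\in\Phi^+\setminus\Phi_{\af}$ satisfy $(\alpha_s,\beta)\leq b$ for all $s\in S$.
\end{proposition}

\begin{proof}
Suppose that $\beta_1,\beta_2,\ldots$ are distinct roots with these properties. By (R4), $h_n=\hgt(\beta_n)$ tends to infinity. After passing to a subsequence, $\beta_n/h_n$ converges to a vector $\delta$ of height $1$ with nonnegative coordinates. Let $I$ be its support.

We have $(\alpha_s,\delta)\leq0$ for all $s$, and $(\delta,\delta)=0$. Therefore $(\alpha_s,\delta)=0$ for $s\in I$, and the connected components of $I$ are affine. For large $n$ the support of $\beta_n$ is connected and contains $I$. It is not equal to $I$, because $\beta_n\notin\Phi_{\af}$. So it contains some $r\notin I$ adjacent to $I$, and we may assume that $r$ does not depend on $n$. Then $(\alpha_r,\delta)<0$.

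Let $\lambda_n\geq 0$ be the largest number such that $\epsilon_n=\beta_n-\lambda_n\delta$ has nonnegative coordinates. Then $\lambda_n/h_n\to1$. The coordinate of $\epsilon_n$ at $r$ is at least $1$ by (R4). We also have $(\delta,\beta_n)\leq0$, and $(\alpha_r,\beta_n)<0$ for large $n$. It follows that
$$1=(\beta_n,\beta_n)\leq(\epsilon_n,\beta_n)\leq b\,(h_n-\lambda_n)+(\alpha_r,\beta_n).$$
Dividing by $h_n$ and taking the limit gives $0\leq(\alpha_r,\delta)$, a contradiction.
\end{proof}

\subsection{Affine inversions}
Proposition \ref{roots} leaves out the roots in $\Phi_{\af}$. We now show that these can be removed from an element without changing its left cell.

\begin{notation}
We put $\af(y)=|N(y)\cap\Phi_{\af}|$. For $I\subseteq S$ we denote by $y_I$ the longest prefix of $y$ in $W_I$. Thus $N(y_I)=N(y)\cap\Phi_I$, and $y_I^{-1}y$ has no left descent in $I$.
\end{notation}

\begin{proposition}\label{affine}
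There is $\kappa_1$ such that every $y\in W$ has a suffix $y^*\sim_L y$ with
$$\af(y)\leq\ell(y)-\ell(y^*)+\kappa_1 .$$
In particular $\af(y)\leq\kappa_1$ if $y$ is left minimal.
\end{proposition}

\begin{proof}
Let $K\subseteq S$ be a set whose connected components are all affine. We first show that the Coxeter group $W_K$ has finitely many left minimal elements. Partition the positive roots of each component $I$ into classes modulo $\mathbb{R}\delta_I$. There are finitely many classes. By (R1) each one is a chain for dominance, and an inversion set meets it in an initial segment. By Dickson's lemma, any infinite subset of $W_K$ therefore contains a sequence $u_1,u_2,\ldots$ with $N(u_1^{-1})\subsetneq N(u_2^{-1})\subsetneq\cdots$. Each $u_i$ is a proper suffix of $u_{i+1}$. If they were all left minimal, the function $a$ of $W_K$ would be unbounded.

Next let $I\neq I'$ be affine, with $I\cup I'$ connected. Proper subsets of $I$ are of finite type, so $I'\not\subseteq I$. Hence some element of $I'\setminus I$ is adjacent to $I$, and $(\delta_I,\delta_{I'})<0$. Write positive roots of $\Phi_I$ and $\Phi_{I'}$ as $\beta=\beta_0+\lambda\delta_I$ and $\beta'=\beta'_0+\lambda'\delta_{I'}$, with $\beta_0,\beta_0'$ in fixed finite sets and $\lambda,\lambda'\geq0$. Then $(\beta,\beta')\leq-1$ as soon as $\lambda$ and $\lambda'$ are both large. By (R2) there is a constant $b$, valid for all such pairs, such that no $y$ has both $\ell(y_I)>b$ and $\ell(y_{I'})>b$.

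Now fix $y$, and let $K$ be the union of the affine sets $I$ with $\ell(y_I)>b$. We have just seen that these sets are the connected components of $K$. Moreover $\af(y)\leq\ell(y_K)+2^{|S|}b$. Write $y=y_K.q$. Let $u$ be a suffix of $y_K$ which is left minimal in $W_K$ and lies in the same left cell of $W_K$ as $y_K$. Its length is bounded by the first paragraph, and $y^*=u.q$ satisfies $y^*\sim_L y$ by (C5).
\end{proof}

\section{The element $\Omega(x,y)$}

\subsection{Definition of $\Omega(x,y)$}
Throughout this section $x,y\in W$ satisfy $D_R(x)=D_L(y)=D$. Then $W_D$ is finite, and $x=x'.w_D$ and $y=w_D.y'$, where $x'$ has no right descent in $D$ and $y'$ has no left descent in $D$. For $K\subseteq D$ put
$$x(K)=x'.w_K,\qquad y(K)=w_K.y'.$$
These are a prefix of $x$ and a suffix of $y$, proper unless $K=D$.

\begin{definition}
We define
$$\Omega(x,y)=\sum_{K\subseteq D}(-1)^{|D\setminus K|}\,T_{x(K)}T_{y(K)} .$$
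Thus $\Omega(x,y)=T_{x'}\,\omega_D\,T_{y'}$, where $\omega_D=\sum_{K\subseteq D}(-1)^{|D\setminus K|}T_{w_K}^2$.
\end{definition}

\begin{lemma}\label{full}
If $T_g$ occurs in $\omega_D$, then $g$ lies in no $W_I$ with $I\subsetneq D$.
\end{lemma}

\begin{proof}
Let $I\subseteq D$ be the smallest set with $g\in W_I$. If $I\not\subseteq K$, then $T_g$ does not occur in $T_{w_K}^2$. If $I\subseteq K$, write $w_K=u.w_I=w_I.u^{-1}$. For $z\in W_I$ we have $T_uT_z=T_{uz}$, so $\tau(T_{u^{-1}}T_uT_z)=\tau(T_z)$. The coefficient of $T_g$ in $T_{w_K}^2$ is then
$$\tau(T_{u^{-1}}T_u\,T_{w_I}T_{g^{-1}}T_{w_I})=\tau(T_{w_I}T_{g^{-1}}T_{w_I}).$$
This does not depend on $K$, so the alternating sum vanishes unless $I=D$.
\end{proof}

\subsection{The support of $\Omega(x,y)$}
For $n\in\mathbb{R}$, let $\HH^{\geq n}$ be the span of the $T_z$ with $\ell(z)\geq n$.

\begin{lemma}\label{lowest}
For all $p,q\in W$ we have $T_pT_q\in\HH^{\geq\ell(pq)}$.
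\end{lemma}

\begin{proof}
We use induction on $\ell(p)$. Write $p=p_1.s$ with $s\in S$. If $sq>q$ then $T_pT_q=T_{p_1}T_{sq}$. Otherwise there is an additional term $(v-v^{-1})T_{p_1}T_q$. In that case $p_1\alpha_s\in N(p_1q)$, and the reflection in this root sends $p_1q$ to $pq$. Hence $\ell(p_1q)>\ell(pq)$.
\end{proof}

\begin{proposition}\label{corner}
There is $\kappa_2$ such that $\Omega(x,y)\in\HH^{\geq n}$ for
$$n=\ell(x)+\ell(y)-2\af(y)-\kappa_2 .$$
\end{proposition}

\begin{proof}
Let $T_g$ occur in $\omega_D$, and put
$$Z=\{\beta\in N(y')\ \vert\ g\beta\in N(x'^{-1})\}.$$
We have $N(gy')=N(g)\sqcup gN(y')$, and $N(x'^{-1})$ does not meet $\Phi_D$. By Lemma \ref{lowest} and (\ref{length}), every term of $T_{x'}T_gT_{y'}=T_{x'}T_{gy'}$ has length at least $\ell(x')+\ell(y')-2|Z|$. There are finitely many pairs $(D,g)$, so it is enough to bound $|Z|-\af(y)$ from above for each of them.

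The form is positive definite on $V_D$. Consider the polyhedron
$$P=\{u\in V_D\ \vert\ (\alpha_s,u)\leq1\ \text{and}\ (\alpha_s,gu)\leq1\ \text{for all}\ s\in D\}.$$
If $u$ belongs to its recession cone, then $u$ and $gu$ both lie in the closed antidominant chamber of $W_D$, so $gu=u$. The stabilizer of a nonzero vector of this chamber is some $W_I$ with $I\subsetneq D$. Lemma \ref{full} gives $u=0$. Thus $P$ is bounded.

Let $\beta\in Z$. Neither $y'$ nor $x'^{-1}$ has a left descent in $D$. By (R1), the orthogonal projection of $\beta$ on $V_D$ lies in $P$. So $(\alpha_s,w_D\beta)\leq b$ for all $s\in D$, where $b\geq 1$ depends only on $P$. On the other hand $w_D\beta\in N(y)$ and $D_L(y)=D$, so (R1) gives $(\alpha_s,w_D\beta)<1$ for all $s\notin D$. By Proposition \ref{roots}, $w_DZ$ is contained in the union of $N(y)\cap\Phi_{\af}$ and a fixed finite set.
\end{proof}

\begin{corollary}\label{estimate}
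Put $\kappa_3=2\kappa_1+\kappa_2$.
\begin{enumerate}
\item We always have $\Omega(x,y)\in\HH^{\geq\ell(x)-\ell(y)+\ell(d_y)-\kappa_3}$.
\item If $y$ is left minimal, then $\Omega(x,y)\in\HH^{\geq\ell(x)+\ell(y)-\kappa_3}$.
\end{enumerate}
\end{corollary}

\begin{proof}
With $y^*$ as in Proposition \ref{affine}, the number $n$ of Proposition \ref{corner} is at least $\ell(x)-\ell(y)+2\ell(y^*)-\kappa_3$. Since $d_{y^*}=d_y$, inequality (\ref{half}) gives $2\ell(y^*)\geq\ell(d_y)$. If $y$ is left minimal then $y^*=y$.
\end{proof}

\section{The cores}

\subsection{Towards the asymptotic ring}
Corollary \ref{estimate} concerns the standard basis. A long $T_z$ can involve very short Kazhdan-Lusztig elements, so some work is needed to carry it over to $\mathbf{J}$.

\begin{definition}
We define the lattice
$$\LL=\bigoplus_{z\in W}v^{a(z)}\mathbb{Z}[v^{-1}]\,c_z\subseteq\HH .$$
For $E\in\LL$ let $e_z$ be the coefficient of $v^{a(z)}c_z$ in $E$. For $k\in\mathbb{N}$ we put
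$$\sigma_k(E)=\sum_{a(z)=k}e_zt_z,\qquad \LL_k=\{E\in\LL\ \vert\ \sigma_j(E)=0\ \text{for all}\ j>k\}.$$
\end{definition}

All the maps $\sigma_k$ vanish on $v^{-1}\LL$. Every product $c_xc_y$ lies in $\LL$, so (\ref{KL}) gives $T_xT_y\in c_xc_y+v^{-1}\LL$. Using (C2) and (C3) we get
\begin{equation}\label{symbol}
T_xT_y\in\LL_{a(y)},\qquad \sigma_k(T_xT_y)=\begin{cases}t_xt_y&\text{if }k=a(y),\\ 0&\text{otherwise.}\end{cases}
\end{equation}
Since $a(y(K))\leq a(y)$, we also have $\Omega(x,y)\in\LL_{a(y)}$.

\begin{lemma}\label{lift}
For each $z\in W$ there is $E_z\in\LL_{a(z)}\cap\HH^{\geq\ell(z)-\kappa_3}$ with $\sigma_{a(z)}(E_z)=t_z$.
\end{lemma}

\begin{proof}
We prove by induction on $\ell(y)$ that, for all $x,y\in W$,
\begin{equation}\label{claim}
t_xt_y\in\sigma_k\big(\LL_k\cap\HH^{\geq\ell(x)-\ell(y)+\ell(d_y)-\kappa_3}\big),\qquad\text{where }k=a(y).
\end{equation}
By (C4), the lemma is the case $(x,y)=(z,d_z)$.

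We may assume $t_xt_y\neq0$. Then $\Omega(x,y)$ is defined, by (C3). By Corollary \ref{estimate} (1), the group on the right of (\ref{claim}) contains
$$\sigma_k(\Omega(x,y))=t_xt_y+\sum_{K}(-1)^{|D\setminus K|}\,t_{x(K)}t_{y(K)} ,$$
where $K$ runs over the proper subsets of $D$ with $a(y(K))=k$. For such a $K$ we have $y(K)\sim_L y$ by (C2), so $d_{y(K)}=d_y$. We also have $\ell(x(K))-\ell(y(K))=\ell(x)-\ell(y)$. By induction, the same group contains each $t_{x(K)}t_{y(K)}$. Hence it contains $t_xt_y$.
\end{proof}

The next proposition is proved by descending induction on the value of $a$, a method also used in \cite{Xie,GX}.

\begin{proposition}\label{support}
There is $\kappa_4$ such that, if $E\in\LL_k\cap\HH^{\geq n}$ and $t_z$ occurs in $\sigma_k(E)$, then $\ell(z)\geq n-\kappa_4$.
\end{proposition}

\begin{proof}
Let $\HH_i=\bigoplus_z v^i\mathbb{Z}[v^{-1}]T_z$. By (\ref{KL}) this is also $\bigoplus_z v^i\mathbb{Z}[v^{-1}]c_z$, and in an element of $\HH_i$ the coefficients of $v^iT_z$ and $v^ic_z$ are equal. Let $A$ be the maximum of $a$, so that $\LL\subseteq\HH_A$. It is enough to prove the following for $k=A,A-1,\ldots,0$.

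\smallskip
\emph{Property $(\ast)_k$: There is $b_k$ such that for all $n$ and all $E\in\LL_k\cap\HH^{\geq n}$, with $\sigma_k(E)=\sum e_zt_z$, we can find $E'\in(E+v^{-1}\LL)\cap\HH^{\geq n-b_k}$ satisfying $E'\in v^k\sum e_zT_z+\HH_{k-1}$.}
\smallskip

Suppose that $(\ast)_j$ holds for $k<j\leq A$, and apply it to the elements of Lemma \ref{lift}. We get a constant $b\geq 0$ and, for each $z$ with $a(z)>k$, an element
$$E'_z\in\LL\cap\HH^{\geq\ell(z)-b}\qquad\text{with}\qquad E'_z\in v^{a(z)}T_z+\HH_{a(z)-1}.$$

We now modify $E$ in steps $i=A,A-1,\ldots,k$. At the start of step $i$ we have an element $F\in E+v^{-1}\LL$ lying in $\HH_i\cap\HH^{\geq n-(A-i)b}$; for $i=A$ it is $E$. Let $m_z$ be the coefficient of $v^iT_z$ in $F$, which is also that of $v^ic_z$. As $F\in\LL$, we have $m_z=0$ when $a(z)<i$. When $a(z)=i$, $m_z$ is the coefficient of $t_z$ in $\sigma_i(F)=\sigma_i(E)$. Replace $F$ by
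$$F-\sum_{a(z)>i}m_z\,v^{i-a(z)}E'_z .$$
The sum lies in $v^{-1}\LL\cap\HH^{\geq n-(A-i+1)b}$, and the new element belongs to $v^i\sum_{a(z)=i}m_zT_z+\HH_{i-1}$.

If $i>k$ then $\sigma_i(E)=0$, so the new element is in $\HH_{i-1}$ and we can continue. If $i=k$ it is the required $E'$. This proves $(\ast)_k$ with $b_k=(A-k+1)b$.
\end{proof}

\subsection{Finiteness of the set of cores}
Put $\kappa=\kappa_3+\kappa_4$.

\begin{proposition}\label{additive}
Let $y$ be left minimal. If $t_z$ occurs in $t_xt_y$, then
$$\ell(z)\geq\ell(x)+\ell(y)-\kappa .$$
\end{proposition}

\begin{proof}
By (C3) the element $\Omega(x,y)$ is defined. For $K\neq D$ we have $a(y(K))<a(y)$, so (\ref{symbol}) gives $\sigma_{a(y)}(\Omega(x,y))=t_xt_y$. Now apply Corollary \ref{estimate} (2) and Proposition \ref{support}.
\end{proof}

\begin{theorem}\label{cores}
\begin{enumerate}
\item Each left cell contains finitely many left minimal elements.
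\item Each right minimal element has a suffix of length at most $\kappa$ in its left cell.
\item Each core has length at most $\kappa$. In particular the set of cores is finite.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $y$ be left minimal. By (C4), $t_{d_y}$ occurs in $t_{y^{-1}}t_y$, and $t_y$ occurs in $t_{d_{y^{-1}}}t_y$. Proposition \ref{additive}, applied to these two products, gives
\begin{equation}\label{two}
2\ell(y)\leq\ell(d_y)+\kappa\qquad\text{and}\qquad\ell(d_{y^{-1}})\leq\kappa .
\end{equation}
The first inequality proves (1).

Let $p$ be right minimal. Then $p^{-1}$ is left minimal by (C1), so the second inequality gives $\ell(d_p)\leq\kappa$. Let $m\sim_L p$ be a left minimal suffix of $p$. Since $d_m=d_p$, the first inequality gives $2\ell(m)\leq2\kappa$. This proves (2). If $p$ is a core then $m=p$, which proves (3).
\end{proof}

\begin{remark}
Over $\mathbb{R}$, the indecomposable Soergel bimodule $B_w$ has class $c_w$ \cite{EW}. Let $w=x.m.y$ with $m$ a core and $m\sim_{LR}w$, and take a reduced expression of $w$ adapted to this factorization. On its Bott-Samelson bimodule consider an idempotent $\mathrm{id}\otimes e_m\otimes\mathrm{id}$, where $e_m$ has image $B_m$. As for the idempotents of \cite{Li}, its image has $B_w$ as a direct summand. Since $m\sim_{LR}w$, this image and $B_w$ generate the same thick tensor ideal. Theorem \ref{cores} says that finitely many idempotents $e_m$ are enough for all $w$.
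\end{remark}

\section{The automaton}

\subsection{Colours and commutation relations}
We want to compare inversions using a finite amount of information. The construction below is an algebraic version of an idea of \cite{HW}. The first lemma is close to results of Fu \cite{Fu}; we include a proof. Let $Q$ be the finite set of numbers $\pm(\alpha,\alpha')$ with $\alpha,\alpha'$ small.

\begin{lemma}\label{cover}
If $\beta\in\Phi^+$ is not small, then it dominates a positive root $\gamma\neq\beta$ with $(\beta,\gamma)\in Q$.
\end{lemma}

\begin{proof}
The positive roots dominated by $\beta$ are inversions of the reflection in $\beta$, so they are finite in number. Choose $\gamma$ maximal for dominance among those different from $\beta$. Then no root lies strictly between $\gamma$ and $\beta$.

As $\gamma$ does not dominate $\beta$, there is $w\in W$ such that $\alpha=w\beta$ and $\alpha'=-w\gamma$ are both positive. By (R4) we can choose $w$ so that $\hgt(\alpha+\alpha')$ is minimal. If $\alpha_s\notin\{\alpha,\alpha'\}$, comparison with $sw$ gives $(\alpha_s,\alpha+\alpha')\leq0$. If $\alpha_s\in\{\alpha,\alpha'\}$, this product is $1-(\beta,\gamma)\leq0$. So $(\eta,\alpha+\alpha')\leq0$ for all $\eta\in\Phi^+$.

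Suppose that $\alpha$ dominates a positive root $\eta\neq\alpha$. Then $(\eta,-\alpha')\geq(\eta,\alpha)\geq1$, so $\eta$ dominates $-\alpha'$ by (R1). Thus $w^{-1}\eta$ lies strictly between $\gamma$ and $\beta$, a contradiction. In the same way, if $\alpha'$ dominates a positive root $\eta\neq\alpha'$, then $-w^{-1}\eta$ lies strictly between $\gamma$ and $\beta$. Hence $\alpha$ and $\alpha'$ are small, and $(\beta,\gamma)=-(\alpha,\alpha')\in Q$.
\end{proof}

Let $Q_0$ be the finite set of products of two roots that lie in $(-1,1)$. The ring $\mathcal{O}$ generated by the numbers $2\cos(\pi/m(s,r))$ is a free $\mathbb{Z}$-module of finite rank. The module $\Lambda=\bigoplus_s\mathcal{O}\alpha_s$ is $W$-stable and contains $\Phi$, and $2(\,\cdot\,,\cdot\,)$ takes values in $\mathcal{O}$ on it. Fix an integer $n\geq1$ such that reduction modulo $n$ is injective on the set of small roots and on the set $2Q\cup2Q_0$.

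\begin{definition}
A \emph{colour} is an element of the finite set $\Lambda/n\Lambda$. The colour of a root $\beta$ is its class $\bar\beta$. Two colours $\bar\lambda,\bar\mu$ \emph{commute} if $2(\lambda,\mu)$ is congruent modulo $n\mathcal{O}$ to an element of $2Q_0$. Two words in the colours are \emph{equivalent} if one is obtained from the other by exchanging adjacent commuting colours a finite number of times.

For a reduced expression $\bar w=(s_1,\ldots,s_l)$ of $w$, list the elements of $N(w)$ as $\beta_i=s_1\cdots s_{i-1}\alpha_{s_i}$, and put $\col(\bar w)=\bar\beta_1\cdots\bar\beta_l$.
\end{definition}

The group $W$ acts on the colours and preserves commutation. The word $\col(\bar w)$ is produced letter by letter by a finite machine, whose state is the image of $s_1\cdots s_i$ in $\mathrm{Aut}(\Lambda/n\Lambda)$. Hence images and preimages of regular languages under $\col$ are regular.

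\begin{lemma}\label{trace}
\begin{enumerate}
\item If two reduced expressions of $w$ list two inversions in opposite orders, then the colours of these inversions commute. Consequently the equivalence class of $\col(\bar w)$ depends only on $w$.
\item Let $\bar p,\bar w$ be reduced expressions of $p,w$. If $\col(\bar w)$ is equivalent to a word beginning with $\col(\bar p)$, then $p$ is a prefix of $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Neither root dominates the other, so their product lies in $Q_0$ by (R1) and (R2). One list can be sorted into the other by adjacent exchanges of such pairs.

(2) We use induction on $\ell(p)$. Let $s$ be the first letter of $\bar p$. By hypothesis there is $i$ such that $\bar\beta_i=\bar\alpha_s$ and $\bar\beta_i$ commutes with $\bar\beta_j$ for all $j<i$. Suppose that $\beta_i$ is not small, and take $\gamma$ as in Lemma \ref{cover}. As $\beta_i$ dominates $\gamma$, we have $\gamma=\beta_j$ for some $j<i$. The number $(\beta_i,\beta_j)\geq1$ lies in $Q\setminus Q_0$. By the choice of $n$ the two colours do not commute, a contradiction.

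So $\beta_i$ is small, and the choice of $n$ gives $\beta_i=\alpha_s$. Thus $s\in D_L(w)$, and by (1) we may assume that $\bar w$ begins with $s$. Two equivalent words with the same first letter remain equivalent when this letter is deleted. Deleting it and acting by $s$, we obtain the hypothesis for $sp$ and $sw$.
\end{proof}

\subsection{Extracting a prefix}
We now describe a machine that recognizes a prefix of $w$ while it reads an arbitrary reduced expression of $w$.

\begin{definition}
Let $b\in\mathbb{N}$. A prefix $p$ of $w$ is \emph{$b$-thin} if, for every prefix $u$ of $w$,
$$|N(p)\cap N(u)|\leq\ell(p\wedge u)+b .$$
\end{definition}

\begin{proposition}\label{machine}
Let $Y\subseteq W$ be regular, and let $X$ be the set of elements having a prefix in $Y$. Suppose that, for some $b$, every element of $X$ has a $b$-thin prefix in $Y$. Then $X$ is regular.
\end{proposition}

\begin{proof}
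Let $\mathcal{A}$ be a finite automaton accepting $\col(\Red(Y))$. We define a nondeterministic finite automaton $\mathcal{A}'$ on the alphabet of colours. Its state consists of a state of $\mathcal{A}$, a word of length at most $b+1$ called the buffer, and a set $U$ of colours. At the start $\mathcal{A}$ is in its initial state, and the buffer and $U$ are empty. There are three moves.
\begin{itemize}
\item \emph{Skip}: read a letter and add it to $U$.
\item \emph{Store}: read a letter which commutes with all the elements of $U$, and append it to the buffer, if there is room.
\item \emph{Release}: without reading, remove from the buffer a letter which commutes with all the earlier letters of the buffer, and feed it to $\mathcal{A}$.
\end{itemize}
A state is accepting if the buffer is empty and $\mathcal{A}$ is in an accepting state. We claim that, for a reduced expression $\bar w$ of $w$, the word $\col(\bar w)$ is accepted if and only if $w\in X$. This will prove the proposition.

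At each moment, the input read so far is equivalent to the word formed by the released letters, then the buffer, then the skipped letters. So if $\col(\bar w)$ is accepted, then $w\in X$ by Lemma \ref{trace} (2).

Conversely let $p\in Y$ be a $b$-thin prefix of $w$, and let $\bar w=(s_1,\ldots,s_l)$. Put $p_i=p\wedge s_1\cdots s_i$. Then $p_0=1$, $p_l=p$, and $p_{i-1}$ is a prefix of $p_i$. Choose a reduced expression $\bar p$ of $p$ passing through all the $p_i$, and extend it to a reduced expression $\bar w'$ of $w$.

At time $i$, store $\bar\beta_i$ if $\beta_i\in N(p)$, and skip it otherwise. Then release the letters corresponding to $N(p_i)\setminus N(p_{i-1})$, in the order given by $\bar p$. After this the buffer corresponds to
$$\big(N(p)\cap N(s_1\cdots s_i)\big)\setminus N(p_i),$$
which has at most $b$ elements. Every commutation required by these moves is between two inversions listed in opposite orders by $\bar w$ and $\bar w'$. So the moves are allowed, by Lemma \ref{trace} (1). At the end the buffer is empty and $\mathcal{A}$ has received $\col(\bar p)$.
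\end{proof}

\begin{corollary}\label{suffix}
If $F\subseteq W$ is finite, the set of elements having a suffix in $F$ is regular.
\end{corollary}

\begin{proof}
A prefix $p$ is always $\ell(p)$-thin. Apply Proposition \ref{machine} to $Y=F^{-1}$ and take inverses.
\end{proof}

\begin{proposition}\label{thin}
There is $\kappa_5$ such that every right minimal prefix of every element of $W$ is $\kappa_5$-thin.
\end{proposition}

\begin{proof}
Here ``bounded'' means bounded in terms of $(W,S)$. Let $p$ and $u$ be prefixes of $w$, with $p$ right minimal. By Proposition \ref{affine} applied to $p^{-1}$, a suffix of $p$ lying in $W_I$, with $I$ affine, has length at most $\kappa_1$. We will use only this property of $p$, and it passes to the suffixes of $p$. So we may cancel $p\wedge u$ from the left of $p$, $u$ and $w$, and assume that
$$D_L(p)\cap D_L(u)=\emptyset .$$
We have to bound $|N(p)\cap N(u)|$.

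By (R1), a root $\beta\in N(p)\cap N(u)$ satisfies $(\alpha_s,\beta)<1$ for all $s$. By Proposition \ref{roots} it lies in $\Phi_{\af}$ or in a fixed finite set. It is therefore enough to bound $\min\{\ell(p_I),\ell(u_I)\}$ for each affine $I$.

Let $I^\perp$ be the set of elements of $S\setminus I$ not adjacent to $I$, and write $p=p_I.q$. If $q\in W_{I^\perp}$, then $p_I$ is a suffix of $p$ and $\ell(p_I)\leq\kappa_1$. Otherwise $q$ has a prefix $q'.r$ with $q'\in W_{I^\perp}$ and $r\in S\setminus I^\perp$. Since $q$ has no left descent in $I$, we have $r\notin I$. Hence $(\alpha_r,\delta_I)<0$.

The root $p_Iq'\alpha_r$ lies in $N(w)$. Let $\gamma\in N(u_I)\setminus N(p_I)$. Then $p_I^{-1}\gamma$ is a positive root of $\Phi_I$, so it is fixed by $q'$. By (R2),
$$-1<(p_Iq'\alpha_r,\gamma)=(\alpha_r,p_I^{-1}\gamma).$$
Only finitely many positive roots of $\Phi_I$ have product greater than $-1$ with $\alpha_r$. Therefore $|N(u_I)\setminus N(p_I)|$ is bounded, say by $b$.

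For $s\in I$ let $Z_s=N(u_I)\cap(\alpha_s+\mathbb{R}\delta_I)$. If $Z_s\neq\emptyset$, then (R1) gives $s\in D_L(u)$. Hence $s\notin D_L(p)$, and (R1) shows that $Z_s$ does not meet $N(p_I)$. So $|Z_s|\leq b$ for all $s\in I$.

Now view $W_I$ as a Euclidean reflection group, whose fundamental alcove $\Delta$ is a simplex. The set $Z_s$ corresponds to the walls separating $\Delta$ from $u_I\Delta$ which are parallel to the face $s$ of $\Delta$ and lie on that side of $\Delta$. So $u_I\Delta$ is contained in the simplex obtained by moving each face of $\Delta$ outwards by $b$ walls. This simplex contains finitely many alcoves, so $\ell(u_I)$ is bounded.
\end{proof}

\subsection{Regularity of cells}
We can now prove Conjecture \ref{conj}.

\begin{theorem}\label{main}
Let $(W,S)$ be a Coxeter system with $S$ finite. Every left, right or two-sided cell of $W$ is regular.
\end{theorem}

\begin{proof}
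Let $X\subseteq W$ be such that $u\in X$ and $w\leq_{LR}u$ imply $w\in X$. We first show that $X$ is regular. Let $Y$ be the set of elements having a suffix in the finite set $\{m\in X\ \vert\ \ell(m)\leq\kappa\}$. It is regular by Corollary \ref{suffix}, and every element with a prefix in $Y$ belongs to $X$.

Conversely let $w\in X$, and let $p\sim_R w$ be a right minimal prefix of $w$. By Theorem \ref{cores} (2) we have $p\in Y$, and by Proposition \ref{thin} this prefix is $\kappa_5$-thin. So $X$ is regular by Proposition \ref{machine}.

Let $\mathbf{c}$ be a two-sided cell. Both $X=\{w\ \vert\ w\leq_{LR}\mathbf{c}\}$ and $X\setminus\mathbf{c}$ are of the kind just considered, so $\mathbf{c}$ is regular.

Let $\Gamma\subseteq\mathbf{c}$ be a left cell, and let $F$ be the set of its left minimal elements. It is finite by Theorem \ref{cores} (1). By (C2), $\Gamma$ is the set of elements of $\mathbf{c}$ having a suffix in $F$, so it is regular by Corollary \ref{suffix}. Finally, right cells are the inverses of left cells.
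\end{proof}

\textbf{Examples.}
\begin{enumerate}
\item Suppose that $m(s,r)=\infty$ for all $s\neq r$. The cores are $1$ and the elements of $S$. The left cell of $s$ consists of the elements whose reduced expression ends in $s$.
\item Suppose that $W$ is extra-large. By the description of $a$ in \cite{Xie}, the cores are the elements $w_I$ with $W_I$ finite. Those with $|I|=2$ are the factors on which the braid morphisms of \cite{Li} act.
\item The counterexample of \cite{Sh} shows that a core need not lie in a finite standard parabolic subgroup.
\end{enumerate}

Our argument gives no explicit value for $\kappa$, because Propositions \ref{roots} and \ref{affine} rest on compactness and on Dickson's lemma. A classification of the cores would give a combinatorial formula for $a$ in every Coxeter group, and seems to us the natural next problem.

\end{document}
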